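\documentclass[journal,onecolumn,11pt]{IEEEtran}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{cite}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black,urlcolor=black]{hyperref}

\allowdisplaybreaks
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LCS}{\operatorname{LCS}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\dlin}{\delta_{\rm lin}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{The Zero-Rate Threshold of Linear and Nonlinear Insertion-Deletion Codes}
\author{Claude}
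\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the largest fraction of worst-case insertions and deletions that $q$-ary codes of positive rate can correct. This zero-rate threshold is known to lie between $1-2/(q+\sqrt q)$ and $1-1/q$, and the best improvement of the upper bound that we know of gives $1/2-10^{-40}$ for $q=2$. Working with noncrossing matchings between three words at a time, we prove that the threshold is at most $1-2/(q+q^{2/3})$ for every $q\ge2$. It therefore equals $1-(2+o(1))/q$, and the codes of Bukh, Guruswami and H\aa stad have the optimal leading constant. In particular, the binary threshold lies between $\sqrt2-1\approx0.4142$ and $0.4425$. Furthermore, over every finite field $\F_q$ we construct linear codes of positive rate that correct any fixed fraction of errors below $1-2/(q+1)$. This improves the fraction $1-\Theta(1/\sqrt q)$ attained by random linear codes, and it gives $1/3$ for binary linear codes. Consequently, the smallest alphabet over which a fraction $1-\eps$ of errors can be corrected at positive rate has size $(2+o(1))/\eps$, whether or not the code is required to be linear.
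\end{abstract}

\section{Introduction}

A channel that inserts or deletes symbols destroys the correspondence between the positions of the sent word and those of the received word. Codes for such errors (insdel errors, for short) go back to Levenshtein \cite{Levenshtein}, and Schulman and Zuckerman \cite{SchulmanZuckerman} gave the first efficient codes of positive rate that correct a constant fraction of them. Several basic quantities that are well understood in the Hamming metric are still unknown for insdel errors; see the surveys \cite{CheraghchiRibeiro,HSSurvey}.

One of them is the largest correctable fraction of errors. For a code $\cC$ of length $n$, let $\LCS(\cC)$ be the largest length of a common subsequence of two distinct codewords. The code corrects $t$ insdel errors exactly when $\LCS(\cC)<n-t$. The \emph{zero-rate threshold} $\delta(q)$ is the supremum of all $\delta$ for which there are $R>0$ and $q$-ary codes of arbitrarily large lengths $n$ with
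\[
|\cC|\ge q^{Rn},\qquad \LCS(\cC)\le(1-\delta)n .
\]
For a prime power $q$, we define $\dlin(q)$ in the same way, allowing only linear codes over $\F_q$.

Among any $q+1$ words, two share a most frequent symbol, so $\delta(q)\le1-1/q$. Bukh and Guruswami \cite{BukhGuruswami} proved that $\delta(q)\ge1-2/(q+1)$, using words that oscillate on very different scales (see also \cite{BukhMa}). Bukh, Guruswami and H\aa stad \cite{BGH} improved this to
\begin{equation}\label{eq:bgh}
\delta(q)\ge1-\frac{2}{q+\sqrt q}
\end{equation}
and asked for the value of $\delta(q)$. The first improvement of the trivial upper bound is due to Guruswami, He and Li \cite{GHL}, who showed that $\delta(2)\le1/2-10^{-40}$. Restricting to the two most frequent symbols turns their theorem into a bound $1-(1+c)/q$ with a similarly small constant $c$. To our knowledge these are the best previous bounds. They leave a factor of almost two in $1-\delta(q)$ for large $q$.

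For linear codes, the gap is much wider. Cheng et al.~\cite{CGHL} showed that random linear codes correct a fraction $\delta$ of errors at rate $(1-\delta)/2-H(\delta)/\log_2q$, where $H$ is the binary entropy function. This gives $\dlin(q)\ge1-(e+o(1))/\sqrt q$, and about $0.095$ for $q=2$. Their half-Plotkin bound, on the other hand, vanishes only at $1-1/q$. Explicit linear codes were given in \cite{CST,CJLWZ}, and those of \cite{CJLWZ} correct a fraction $1-\eps$ over fields of size polynomial in $1/\eps$. Algebraic geometry codes over fields of constant size are studied in \cite{VHT}.

Recently, Liu, Tang and Zhou \cite{LTZ} investigated how the insdel distance of a fixed linear code depends on the order of its coordinates. They treat a common subsequence as a noncrossing matching, set its diagonal edges aside, and control the other edges by a random order or by counting the pairs of blocks that the matching visits. They also prove that every projective linear code of dimension at least two has $\LCS(\cC)\ge(1/2-o(1))n/\sqrt q$ when $q$ and $n/\sqrt q$ are large. Thus projective codes cannot improve on the order $1/\sqrt q$ of random linear codes.

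We apply this view of common subsequences to the following two questions.

\vspace{0.5em}
\noindent\emph{Question 1.}
How does $1-\delta(q)$ behave for large $q$? In particular, is the factor $2$ in Eq.~\eqref{eq:bgh} necessary?

\vspace{0.5em}
\noindent\emph{Question 2.}
Can linear codes correct as large a fraction of errors as unrestricted codes, or is $1-\dlin(q)$ of order $1/\sqrt q$?
\vspace{0.5em}

We obtain the following answers. Table~\ref{tab:bounds} lists some numerical values.

\begin{itemize}
\item \textbf{The zero-rate threshold is $1-(2+o(1))/q$.}
For every $q\ge2$, we prove (Theorem~\ref{thm:upper}) that
\[
\delta(q)\le1-\frac{2}{q+q^{2/3}} .
\]
In particular, $\delta(2)<0.4425$. The proof converts a bound on noncrossing matchings into weights on pairs of positions. The total weight of the cyclic triangles among three words can be computed exactly, and each symbol is forced to contribute a share of it.

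\item \textbf{Linear codes attain the same leading constant.}
For every prime power $q$, we prove (Theorem~\ref{thm:linear}) that
\[
\dlin(q)\ge1-\frac2{q+1}.
\]
In particular, $\dlin(2)\ge1/3$. The codes repeat coordinates in runs of many different lengths. A random order, as in \cite{LTZ}, places the runs so that distinct runs of equal length can rarely be matched.

\item \textbf{The optimal alphabet size in the high-noise regime is $(2+o(1))/\eps$.}
This is the smallest size that permits positive rate against a fraction $1-\eps$ of errors, for linear and for unrestricted codes (Corollary~\ref{cor:final}).
\end{itemize}

We do not determine $\delta(q)$ or $\dlin(q)$ exactly for any fixed $q$.

\begin{table}[t]
\centering
\caption{Bounds on the zero-rate thresholds, rounded to four decimals.}
\label{tab:bounds}
\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|c|c|c|c|c|}
\hline
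Bound & Source & $q=2$ & $q=3$ & $q=4$ & $q=8$ & $q=64$\\
\hline
$\dlin(q)\ge1-2/(q+1)$ & Theorem~\ref{thm:linear} & $0.3333$ & $0.5000$ & $0.6000$ & $0.7778$ & $0.9692$\\
\hline
$\delta(q)\ge1-2/(q+\sqrt q)$ & \cite{BGH} & $0.4142$ & $0.5774$ & $0.6667$ & $0.8153$ & $0.9722$\\
\hline
$\delta(q)\le1-2/(q+q^{2/3})$ & Theorem~\ref{thm:upper} & $0.4425$ & $0.6063$ & $0.6932$ & $0.8333$ & $0.9750$\\
\hline
$\delta(q)\le1-1/q$ & trivial & $0.5000$ & $0.6667$ & $0.7500$ & $0.8750$ & $0.9844$\\
\hline
\end{tabular}
\end{table}

\subsection*{Organization of the paper}

Section~\ref{sec:prelim} collects facts about noncrossing matchings, weighted tournaments and stationary processes. Section~\ref{sec:upper} proves the upper bound, first for finite families of words, then for ergodic processes, and then for codes. Section~\ref{sec:linear} constructs the linear codes and can be read independently of Section~\ref{sec:upper}. Section~\ref{sec:conclusion} discusses what remains open.

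\section{Preliminaries}\label{sec:prelim}

Throughout, $\Sigma$ is an alphabet of size $q\ge2$, $[n]=\{1,\ldots,n\}$, and $x_+=\max\{x,0\}$. For a word $\bu$ and an interval $I$ of positions, $\bu_I$ is the corresponding substring.

\subsection{Common Subsequences and Noncrossing Matchings}

The \emph{relation graph} of two words $\bu,\bv$ is the bipartite graph with an edge $(i,j)$ whenever $u_i=v_j$. We call $i$ the \emph{first end} and $j$ the \emph{second end} of this edge. A set of edges is a \emph{noncrossing matching} if it can be listed so that both ends strictly increase. Thus $\LCS(\bu,\bv)$ is the largest size of a noncrossing matching in the relation graph. We use the block argument of \cite{LTZ} in the following form.

\begin{lemma}\label{lem:blocks}
Let $M$ be a noncrossing matching between intervals $I$ and $J$, which are divided into $m$ and $m'$ consecutive blocks, respectively. Call the set of edges of $M$ between one pair of blocks a \emph{piece} if it is nonempty. Then there are at most $m+m'-1$ pieces. The intervals spanned by the first ends of different pieces are disjoint, and so are those spanned by their second ends.
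\end{lemma}

\begin{proof}
Both block indices are nondecreasing along $M$. Hence each piece consists of consecutive edges of $M$, and the sum of the two indices increases from one piece to the next.
\end{proof}

The next result concerns a directed graph whose vertices are ordered at random, with the same order used for tails and for heads.

\begin{proposition}[\cite{LTZ}]\label{prop:random-order}
Let $G$ be a loopless directed graph with at most $m$ edges, and let $r\ge1$. Under a uniformly random order of the vertices, the probability that $G$ has a noncrossing matching with $r$ edges is at most
\[
\binom mr\frac{2^r}{r!}\le\left(\frac{2e^2m}{r^2}\right)^r .
\]
\end{proposition}

As in \cite{BukhGuruswami}, we compare the length of a common subsequence with the total length of the two substrings that contain it. The following example shows the effect of allowing substrings of different lengths.

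\begin{example}
Let $\bu=(01)^N$ and $\bv=0^N1^N$. Then $\LCS(\bu,\bv)=N+1$, about a quarter of the total length $4N$. However, $0^N$ is a common subsequence of $\bu$ and the first half of $\bv$, and its length is a third of their total length $3N$. If two long words take the roles of $\bu$ and $\bv$ in turn, the unequal lengths can compensate each other.
\end{example}

\subsection{Cyclic Triangles in Weighted Tournaments}

The number of cyclic triangles in a tournament is determined by its outdegrees \cite{KendallSmith}. We need the following consequence for weighted tournaments.

\begin{lemma}\label{lem:tournament}
Let $V$ be a set of size $h$, and let $w:V\times V\to[0,\infty)$ satisfy $w(x,y)+w(y,x)\ge1$ for all $x,y\in V$, including $x=y$. If $\sum_xw(x,y)\le b$ for every $y$, then
\[
\sum_{x,y,z\in V}w(x,y)w(y,z)w(z,x)\ge(h-b)_+^3 .
\]
\end{lemma}

\begin{proof}
Put $D=h-b$, and assume $D>0$. By decreasing the weights, we may assume that $w(x,y)+w(y,x)=1$ for all $x,y$. Then every outdegree $d(y)=\sum_xw(y,x)$ is at least $D$. Apply the identity
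\[
rst+(1-r)(1-s)(1-t)=1-r(1-t)-s(1-r)-t(1-s)
\]
to $r=w(x,y)$, $s=w(y,z)$, $t=w(z,x)$, and sum over all triples. This gives
\begin{equation}\label{eq:score}
2\sum_{x,y,z}w(x,y)w(y,z)w(z,x)=h^3-3\sum_yd(y)^2 .
\end{equation}

Let $f$ be the nondecreasing step function on $[0,h]$ whose values on the unit intervals are the outdegrees, and let $F(t)=\int_0^tf$. Any $t$ vertices have total outdegree at least $t^2/2$, with equality for $t=h$. Hence $2D\le h$, and
\[
F(t)\ge G(t):=\max\{Dt,t^2/2\}
\]
at all integers $t\in[0,h]$, with equality at $0$ and $h$. Since $G$ is convex and $F$ is linear between integers, $F\ge G$ on $[0,h]$. The derivative $g$ of $G$ equals $D$ for $t<2D$ and equals $t$ for $t>2D$. As $f+g$ is nondecreasing, integration by parts gives
\[
\int_0^h(g^2-f^2)=\int_0^h(F-G)\,d(f+g)\ge0 .
\]
Therefore $\sum_yd(y)^2\le\int_0^hg^2=(h^3-2D^3)/3$, and Eq.~\eqref{eq:score} proves the lemma.
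\end{proof}

\subsection{Stationary Processes}

We use Birkhoff's ergodic theorem and the fact that every stationary law on $\Sigma^{\Z}$ is a mixture of ergodic ones \cite{EinsiedlerWard}. We also use Kingman's theorem \cite{Kingman} in the following form. If $\varphi$ preserves a probability measure, and random variables $0\le Z_t\le Ct$ satisfy $Z_{s+t}\ge Z_s+Z_t\circ\varphi^s$, then $Z_t/t$ converges almost surely and in $L^1$.

\begin{lemma}\label{lem:shape}
Let $X,Y$ be independent copies of a stationary ergodic process over $\Sigma$. Then the limit
\[
\gamma(X)=\lim_{\ell\to\infty}\frac1\ell\,\mathbb E\bigl[\LCS(X_{[\ell]},Y_{[\ell]})\bigr]
\]
exists. Moreover, for every fixed integer $k\ge1$, the following holds with probability tending to one as $t\to\infty$: for all intervals $I,J\subseteq[kt]$,
\[
\LCS(X_I,Y_J)\le\frac{\gamma(X)}2\bigl(|I|+|J|\bigr)+3t .
\]
\end{lemma}

\begin{proof}
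For positive integers $a,b$, Kingman's theorem shows that $\LCS(X_{[at]},Y_{[bt]})/t$ converges almost surely and in $L^1$ to a limit $V_{a,b}$. Shifting only $X$, or only $Y$, by one position changes this LCS by at most one. Thus $V_{a,b}$ is invariant under each of the two shifts, and it is constant by ergodicity and Fubini's theorem. In particular, $\gamma(X)=V_{1,1}$.

Exchanging $X$ and $Y$ gives $V_{a,b}=V_{b,a}$. Concatenating common subsequences and taking expectations gives
\[
2V_{a,b}=V_{a,b}+V_{b,a}\le V_{a+b,a+b}=(a+b)\gamma(X).
\]
Divide $[kt]$ into $k$ blocks of length $t$. There are boundedly many pairs of intervals that are unions of blocks. By stationarity, with probability tending to one, all these pairs satisfy the claimed bound with $t$ in place of $3t$. Any interval becomes a union of blocks after adding at most $2t$ positions, and $\gamma(X)\le1$. This proves the claim.
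\end{proof}

\section{An Upper Bound on the Zero-Rate Threshold}\label{sec:upper}

In this section, we write
\[
\gamma_q=\frac2{q+q^{2/3}} .
\]
We first prove an inequality for any large family of words. We then apply it to independent copies of an ergodic process, and finally pass from processes to codes.

\subsection{Noncrossing Matchings in a Large Family of Words}

A bound on all noncrossing matchings between two words can be certified by a potential function. Potentials of this kind are standard in last-passage percolation \cite{GRS}.

\begin{lemma}\label{lem:potential}
Let $\bu,\bv\in\Sigma^N$ and $\alpha,\eps\ge0$. Suppose that
\begin{equation}\label{eq:span}
\LCS(\bu_I,\bv_J)\le\alpha\bigl(|I|+|J|\bigr)+\eps N
\qquad\text{for all intervals }I,J\subseteq[N].
\end{equation}
Extend both words periodically to $\Z$, and put $A=(\alpha+\eps)N$. Then there is a function $L:\Z^2\to\mathbb R$, nondecreasing in each variable, such that
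\begin{align}
&L(i+N,j)=L(i,j+N)=L(i,j)+A,\label{eq:periods}\\
&L(i,j)\ge L(i-1,j-1)+1\qquad\text{whenever }u_i=v_j.\label{eq:jump}
\end{align}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:blocks}, a noncrossing matching between $m$ periods of $\bu$ and $m'$ periods of $\bv$ has at most $m+m'$ pieces. Applying Eq.~\eqref{eq:span} to each piece shows that it has at most $A(m+m')$ edges. Define
\[
L(i,j)=\sup\bigl\{A(a+b)+\LCS(\bu_{(aN,i]},\bv_{(bN,j]}):\ a,b\in\Z,\ aN\le i,\ bN\le j\bigr\}.
\]
The preceding bound gives $L(i,j)\le A(\lceil i/N\rceil+\lceil j/N\rceil)$, so $L$ is finite. It is clearly nondecreasing. Replacing $a$ by $a+1$, or $b$ by $b+1$, gives Eq.~\eqref{eq:periods}. Appending the edge $(i,j)$ to a matching gives Eq.~\eqref{eq:jump}.
\end{proof}

Now let $\bu^1,\ldots,\bu^m\in\Sigma^N$, and suppose that every two of these words satisfy Eq.~\eqref{eq:span}. For $r<s$, choose a potential $L_{rs}$ for $(\bu^r,\bu^s)$, and put $L_{sr}(j,i)=L_{rs}(i,j)$. Let $V_r=\{r\}\times[N]$ be the set of positions of $\bu^r$. For $x=(r,i)$ and $y=(s,j)$ with $r\ne s$, define
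\[
w(x,y)=\tfrac12\bigl(L_{rs}(i,j)-L_{rs}(i-1,j)+L_{rs}(i,j-1)-L_{rs}(i-1,j-1)\bigr)\ge0 .
\]
Then $w(x,y)+w(y,x)=L_{rs}(i,j)-L_{rs}(i-1,j-1)$. Hence Eqs.~\eqref{eq:periods} and \eqref{eq:jump} give
\begin{equation}\label{eq:weights}
\sum_{x\in V_r}w(x,y)=A,
\qquad\text{and}\qquad
w(x,y)+w(y,x)\ge1\quad\text{if }u^r_i=u^s_j .
\end{equation}
The total weight of the cyclic triangles among three words turns out to depend only on $A$.

\begin{lemma}\label{lem:trace}
For distinct $r,s,t\in[m]$,
\[
\sum_{x\in V_r}\sum_{y\in V_s}\sum_{z\in V_t}
\bigl(w(x,y)w(y,z)w(z,x)+w(y,x)w(z,y)w(x,z)\bigr)=2A^3 .
\]
\end{lemma}

\begin{proof}
All matrices below are indexed by $\Z/N\Z$. By Eq.~\eqref{eq:periods}, the formula $\Phi_{rs}(i,j)=L_{rs}(i,j)-A(i+j)/N$ defines such a matrix. Let $S$ be the cyclic shift, so that $(Sf)(i)=f(i-1)$. Put $D=\mathrm{Id}-S$ and $P=(\mathrm{Id}+S)/2$, and let $U$ have all entries equal to $A/N$. For $x=(r,i)$ and $y=(s,j)$, the weights $w(x,y)$ and $w(y,x)$ are the $(i,j)$ entries of
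\[
W_{rs}=U+D\Phi_{rs}P^{\top}
\qquad\text{and}\qquad
W'_{rs}=U+P\Phi_{rs}D^{\top},
\]
respectively. The sum in the lemma is therefore $\tr(W_{rs}W_{st}W_{tr})+\tr(W'_{rs}W'_{st}W'_{tr})$.

Expand both products. Since $UD=0$ and $D^{\top}U=0$, and the trace is invariant under cyclic shifts of the factors, every term with exactly one or two factors $U$ vanishes. Also, $\tr(U^3)=A^3$. With $Z=P^{\top}D$, the sum equals
\[
2A^3+\tr(\Phi_{rs}Z\Phi_{st}Z\Phi_{tr}Z)+\tr(\Phi_{rs}Z^{\top}\Phi_{st}Z^{\top}\Phi_{tr}Z^{\top}).
\]
Finally, $Z=(S^{\top}-S)/2$ satisfies $Z^{\top}=-Z$, so the two traces cancel.
\end{proof}

\begin{remark}
Geometrically, Lemma~\ref{lem:trace} integrates the Jacobian of the map $(i,j,k)\mapsto(L_{rs}(i,j),L_{st}(j,k),L_{tr}(k,i))$ over one period. The use of three words is inspired by a lemma of Beame and Huynh-Ngoc \cite{BeameHuynh}, by which two of any three permutations of $[n]$ have a common subsequence of length at least $n^{1/3}$. Bukh and Zhou \cite{BukhZhou} extended that lemma to words with repeated symbols.
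\end{remark}

We now compare this total with the triangles whose three positions carry the same symbol.

\begin{proposition}\label{prop:family}
If every two of the words $\bu^1,\ldots,\bu^m\in\Sigma^N$ satisfy Eq.~\eqref{eq:span}, then
\[
q\left(\frac1q-\alpha-\eps-\frac1m\right)_+^3\le(\alpha+\eps)^3+\frac3m .
\]
\end{proposition}

\begin{proof}
On $V=V_1\cup\cdots\cup V_m$, put $\widetilde w(x,y)=\min\{w(x,y),1\}$ if $x$ and $y$ belong to different words, and $\widetilde w(x,y)=1/2$ otherwise. By Lemma~\ref{lem:trace}, the ordered triples from three different words contribute at most $m(m-1)(m-2)A^3$ to the sum below. There are at most $3m^2N^3$ other triples. Hence
\begin{equation}\label{eq:all-triangles}
\sum_{x,y,z\in V}\widetilde w(x,y)\widetilde w(y,z)\widetilde w(z,x)\le m^3A^3+3m^2N^3 .
\end{equation}

For $a\in\Sigma$, let $V(a)\subseteq V$ consist of the positions that carry $a$. By Eq.~\eqref{eq:weights}, Lemma~\ref{lem:tournament} applies to $\widetilde w$ on $V(a)$ with $b=mA+N$. The sets $V(a)$ partition $V$, and $x\mapsto x_+^3$ is convex. The left side of Eq.~\eqref{eq:all-triangles} is therefore at least
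\[
\sum_{a\in\Sigma}\bigl(|V(a)|-mA-N\bigr)_+^3\ge q\left(\frac{mN}q-mA-N\right)_+^3 .
\]
Dividing by $m^3N^3$ completes the proof.
\end{proof}

\begin{corollary}\label{cor:ergodic}
Every stationary ergodic process $X$ over $\Sigma$ satisfies $\gamma(X)\ge\gamma_q$.
\end{corollary}

\begin{proof}
Fix $m$ and $k$, and take $m$ independent copies of $X$. By Lemma~\ref{lem:shape}, for large $t$ there is a positive probability that their prefixes of length $N=kt$ pairwise satisfy Eq.~\eqref{eq:span} with $\alpha=\gamma(X)/2$ and $\eps=3/k$. Apply Proposition~\ref{prop:family}, and let $m,k\to\infty$. We obtain $q(1/q-\alpha)_+^3\le\alpha^3$. Thus $1/q-\alpha\le q^{-1/3}\alpha$, which means that $\alpha\ge1/(q+q^{2/3})$.
\end{proof}

\subsection{Long Common Subsequences in Codes of Positive Rate}

It remains to find two codewords that look locally like samples of the same ergodic process. As in \cite{GHL}, we apply the pigeonhole principle to local statistics of the codewords.

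\begin{theorem}\label{thm:upper}
Let $q\ge2$ and $R,\eps>0$. For all sufficiently large $n$, every code $\cC\subseteq\Sigma^n$ with $|\cC|\ge q^{Rn}$ satisfies $\LCS(\cC)\ge(\gamma_q-\eps)n$. Consequently,
\[
\delta(q)\le1-\frac2{q+q^{2/3}} .
\]
\end{theorem}

\begin{proof}
Suppose that there are counterexamples $\cC_n$ for infinitely many $n$. Then $\eps<\gamma_q$. Fix $0<\tau<\eps/11$ such that $1/\tau$ is an integer.

For each codeword, count the occurrences of every word of length $\lfloor\frac12\log_qn\rfloor$ as a cyclic substring. There are at most $(n+1)^{\sqrt n}$ possible lists of counts. After passing to subcodes of size at least $q^{Rn/2}$, we may assume that all words of $\cC_n$ have the same list. They then also have the same frequencies of all shorter cyclic substrings. Along a subsequence of values of $n$, the frequency of every fixed word converges. The limits define a stationary law $\nu$ on $\Sigma^{\Z}$.

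Call a distribution $\pi$ on $\Sigma^\ell$ \emph{rich} if two independent samples from $\pi$ have expected LCS at least $(\gamma_q-\tau)\ell$. By Corollary~\ref{cor:ergodic}, each ergodic component of $\nu$ has a rich $\ell$-dimensional marginal for all large $\ell$. Fix $\ell$ so that this marginal is rich for a set of components of measure at least $1-\tau$.

Let $H$ be a multiple of $\ell$, and put $N=H/\tau$ and $N'=N+\ell$. For $\mathbf x\in\Sigma^{N'}$ and $0\le s<N$, write $\mathbf x[s]=\mathbf x_{(s,s+\ell]}$. Call $\mathbf x$ \emph{regular} if there is a rich $\pi$ with the following property: whenever $s$ is uniform on $H$ consecutive integers in $[0,N)$, the law of $\mathbf x[s]$ is within total variation distance $\tau$ of $\pi$.

For almost every sample from an ergodic component with marginal $\pi$, Birkhoff's theorem shows that the counts of the first $t$ substrings of length $\ell$ are $t\pi+o(t)$. The error is $o(H)$ uniformly for $t\le N$. We may therefore fix $H$ so large that the regular words have $\nu$-probability at least $1-2\tau$, and also
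\begin{equation}\label{eq:cheap}
2(H+1)^{q^\ell}\le q^{RN'/4}.
\end{equation}

For large $n$ in our subsequence, at least a fraction $1-3\tau$ of the cyclic substrings of length $N'$ in each codeword are regular. A residue class modulo $N'$ cuts the codeword into disjoint \emph{segments} of length $N'$, with short remainders at the two ends. By averaging, some residue gives at least $(1-4\tau)n/N'$ regular segments. Record such a residue. For each segment $\mathbf x$, record whether it is regular, together with the law of $\mathbf x[s]$ for uniform $0\le s<H$. By Eq.~\eqref{eq:cheap}, there are at most $N'q^{Rn/4}<|\cC_n|$ records. Hence two distinct codewords $\bu,\bv$ have the same record.

Let $\mathbf x,\mathbf y$ be corresponding regular segments of $\bu,\bv$, and let $\pi$ be a rich distribution witnessing the regularity of $\mathbf x$. Since the records agree, the law of $\mathbf y[s]$ on any $H$ consecutive values of $s$ is within $3\tau$ of $\pi$. Choose integers $0\le s<N-H$ and $0\le h<H$ independently and uniformly. The law of $\mathbf x[s]$ is within $\tau$ of $\pi$, because $H$ divides $N$. Conditional on $s$, the law of $\mathbf y[s+h]$ is within $3\tau$ of $\pi$. The joint law is thus within $4\tau$ of $\pi\times\pi$, and
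\[
\mathbb E\bigl[\LCS(\mathbf x[s],\mathbf y[s+h])\bigr]\ge(\gamma_q-5\tau)\ell .
\]
Fix $h$ and the residue of $s$ modulo $\ell$ so that the conditional expectation is at least this large. The remaining $(N-H)/\ell$ values of $s$ give consecutive disjoint substrings in both $\mathbf x$ and $\mathbf y$. Hence $\LCS(\mathbf x,\mathbf y)\ge(\gamma_q-5\tau)(1-\tau)N$. Summing over the regular segments and using $N/N'\ge1-\tau$, we get
\[
\LCS(\bu,\bv)\ge(\gamma_q-5\tau)(1-\tau)^2(1-4\tau)n\ge(\gamma_q-11\tau)n>(\gamma_q-\eps)n .
\]
This contradicts the choice of $\cC_n$.
\end{proof}

\begin{remark}
The bound of \cite{GHL} already holds for codes of size $2^{\operatorname{polylog}n}$. Theorem~\ref{thm:upper} assumes positive rate, which is all that the threshold requires, and its proof gives no explicit bound on $n$.
\end{remark}

\section{Linear Codes Correcting a Large Fraction of Insdel Errors}\label{sec:linear}

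We now show that linear codes reach the bound that Bukh and Guruswami \cite{BukhGuruswami} proved for unrestricted codes. Their construction lets the message choose the lengths of the runs. In our codes the runs are the same for all codewords, and only the symbols on them vary.

\begin{theorem}\label{thm:linear}
Let $q$ be a prime power, and let $0<\eta<1/3$. There are $R>0$ and linear codes $\cC$ over $\F_q$ of arbitrarily large lengths $n$ and rate at least $R$ such that
\[
\LCS(\cC)\le\left(\frac2{q+1}+9\eta\right)n .
\]
Consequently, $\dlin(q)\ge1-2/(q+1)$.
\end{theorem}

\subsection{The Construction}

Put
\[
\theta=\frac{\eta}{2\ln(1/\eta)},\qquad T=\lceil100/\theta\rceil,\qquad \Lambda=[T^2]\times\Z/(T+1)\Z .
\]
The elements of $\Lambda$ will serve as labels that determine the positions of the runs. The first lemma provides label sequences with the self-matching property introduced in \cite{HS}.

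\begin{lemma}\label{lem:labels}
For every $h\ge1$, there are $\lambda_1,\ldots,\lambda_h\in\Lambda$ such that $\lambda_i\ne\lambda_j$ whenever $0<|i-j|\le T$, and every noncrossing matching of pairs $(i,j)$ with $i\ne j$ and $\lambda_i=\lambda_j$ has at most $4h/T$ edges.
\end{lemma}

\begin{proof}
Color $h$ vertices as evenly as possible with the colors in $[T^2]$, and join distinct vertices of equal color in both directions. This gives at most $h^2/T^2$ edges. Since $2e^2<16$, Proposition~\ref{prop:random-order} yields an order with no noncrossing matching of size $\lceil4h/T\rceil$. Let $\lambda_i$ consist of the color of the $i$-th vertex and the residue of $i$ modulo $T+1$.
\end{proof}

Recall that $\sqrt{(a_1+a_2)(b_1+b_2)}\ge\sqrt{a_1b_1}+\sqrt{a_2b_2}$ for nonnegative numbers, with equality only if $a_1b_2=a_2b_1$. The second lemma assigns offsets to the labels so that this inequality is strict.

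\begin{lemma}\label{lem:offsets}
There are rationals $\xi_\lambda\in(0,1/4)$, $\lambda\in\Lambda$, and a constant $c>0$ with the following property. Let $(\lambda,\lambda',\lambda'')$ and $(\mu,\mu',\mu'')$ each consist of three distinct labels, with $\lambda\ne\mu$. For $t_1,\ldots,t_4\in[T]$, put
\[
a_1=t_1+\xi_{\lambda'}-\xi_\lambda,\quad
a_2=t_2+\xi_{\lambda''}-\xi_{\lambda'},\quad
b_1=t_3+\xi_{\mu'}-\xi_\mu,\quad
b_2=t_4+\xi_{\mu''}-\xi_{\mu'} .
\]
Then $\sqrt{(a_1+a_2)(b_1+b_2)}\ge\sqrt{a_1b_1}+\sqrt{a_2b_2}+c$.
\end{lemma}

\begin{proof}
Regard the $\xi_\lambda$ as indeterminates. If $a_1b_2-a_2b_1$ were the zero polynomial, unique factorization would make $a_1$ a constant multiple of $a_2$ or of $b_1$. The first case is impossible because $\xi_\lambda$ does not occur in $a_2$. In the second case the constant terms show that the multiple is positive, which forces $\lambda=\mu$. We thus have finitely many nonzero polynomials. Choose a rational point of $(0,1/4)^\Lambda$ at which none vanishes, and let $c$ be the smallest of the resulting gaps.
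\end{proof}

Fix a positive rational $\eps\le\min\{\eta/4,c\theta\eta/12\}$, put $K=\lceil\eps^{-1}\ln(1/\eta)\rceil$, and fix a power $Q>1/\eta$ of $q$. Let $B\ge T$ be a large integer such that $\eps B$ and all $\xi_\lambda B$ are integers, and let $n=n_0QB^K$. In the rest of this section, the constants in $O(\cdot)$ may depend on $q,\eta,\eps,K,Q$, but not on $B$ or $n$.

Divide $[n]$ into $n_0$ consecutive \emph{frames}, and divide each frame into $Q$ \emph{cells of level $K$}, each of length $B^K$. For $k=K,K-1,\ldots,1$, proceed as follows.
\begin{enumerate}
\item Label all cells of level $k$ from left to right by a sequence from Lemma~\ref{lem:labels}.
\item In a cell with label $\lambda$, declare the $\eps B^k$ positions following its first $\xi_\lambda B^k$ positions to be a \emph{run of level $k$}.
\item Divide the rest of the cell into cells of level $k-1$, each an interval of length $B^{k-1}$.
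\end{enumerate}
A cell of level $0$ is a single position, which we regard as a run of level $0$. The runs partition $[n]$. Let $\Omega_k$ be the union of the runs of level at most $k$, which is also the union of the cells of level $k$. Put $\Omega_{-1}=\emptyset$, and write $|I|_k=|I\cap\Omega_k|$. For $k\ge1$, an interval $I$ meets at most $|I|_k/B^k+2$ runs of level $k$, and
\begin{equation}\label{eq:level-density}
|I|_k-|I|_{k-1}=\eps|I|_k+O(B^k).
\end{equation}

Let $\phi_0,\ldots,\phi_{Q-1}$ be all the $\F_q$-linear maps $\F_Q\to\F_q$. For $\mathbf z\in\F_Q^{n_0}$, define $E(\mathbf z)\in\F_q^n$ by filling the $i$-th run of each level in the $j$-th frame with the symbol $\phi_{i\bmod Q}(z_j)$. The map $E$ is $\F_q$-linear and injective. Since $Q>1/\eta$, the Gilbert--Varshamov bound gives linear codes $\cC_0\subseteq\F_Q^{n_0}$ with Hamming distance at least $(1-\eta)n_0$ and rate bounded away from zero. We take
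\[
\cC=E(\cC_0).
\]
For fixed $B$, the rate of $\cC$ is bounded away from zero as $n_0\to\infty$.

Until the proof of Theorem~\ref{thm:linear}, let $\bu=E(\mathbf z)$ and $\bv=E(\mathbf z')$, where
\begin{equation}\label{eq:generic}
z_j\ne0,\qquad z'_j\ne0,\qquad z_j\ne z'_j\qquad\text{for all }j\in[n_0].
\end{equation}
In each of $\bu$, $\bv$ and $\bu-\bv$, any $Q$ consecutive runs of one level in one frame carry all symbols equally often. The cells of level $k$ in a frame fall into groups of $Q$ consecutive cells. Each group contains a multiple of $Q$ consecutive runs of every level up to $k$, and an interval meets at most two groups without containing them. Hence, for every interval $I$, every $a\in\F_q$ and every $k\ge0$,
\begin{align}
|\{i\in I\cap\Omega_k:u_i=a\}|&\le|I|_k/q+O(B^k),\label{eq:balanced}\\
|\{i\in I\cap(\Omega_k\setminus\Omega_{k-1}):u_i=v_i\}|&\le\bigl(|I|_k-|I|_{k-1}\bigr)/q+O(B^k).\label{eq:agree}
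\end{align}
Eq.~\eqref{eq:balanced} also holds for $\bv$.

We refine the splitting into diagonal and other edges used in \cite{LTZ}. An edge of the relation graph of $\bu,\bv$ is \emph{internal} if its ends lie in the same run, \emph{parallel} if they lie in distinct runs of the same level, and \emph{mixed} if they lie in runs of different levels.

\subsection{Noncrossing Matchings of Parallel Edges}

To match many distinct runs of one level, a matching must often change its slope. The next proof shows that this can happen at only boundedly many levels.

\begin{lemma}\label{lem:parallel}
If $n_0$ is sufficiently large, every noncrossing matching $M$ of parallel edges has $|M|\le4\eta n$.
\end{lemma}

\begin{proof}
At most $|\Omega_0|=(1-\eps)^Kn\le\eta n$ edges of $M$ have level $0$. For $k\ge1$, let $M_k$ be a maximal set of edges of $M$ of level $k$ whose first ends lie in distinct runs and whose second ends lie in distinct runs. By maximality, $M$ has at most $2\eps B^k|M_k|$ edges of level $k$. Put $h_k=n/B^k$, so that there are at most $h_k$ runs of level $k$. Call $k$ \emph{heavy} if $|M_k|\ge\theta h_k$.

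To each edge of $M_k$ associate the point of $[0,n]^2$ formed by the starting positions of its two runs. List the points of $M_k\cup\cdots\cup M_K$ in the order of $M$, preceded by $(0,0)$ and followed by $(n,n)$. Both coordinates are nondecreasing along this list. Let $F_k$ be the sum of $\sqrt{ab}$ over the differences $(a,b)$ of consecutive points. Removing an intermediate point never decreases such a sum, so
\[
0\le F_1\le\cdots\le F_{K+1}=n .
\]

Let $k$ be heavy. Split $M_k$ into $\lfloor|M_k|/3\rfloor$ disjoint triples of consecutive edges, and discard the following triples.
\begin{enumerate}
\item Those for which, in $\bu$ or in $\bv$, the indices of the first and third runs among all runs of level $k$ differ by more than $T$. There are at most $2h_k/T$ of these.
\item Those for which, in $\bu$ or in $\bv$, a run of higher level lies between the first and third runs. There are at most $2h_k/B$ runs of higher level, so there are at most $4h_k/T$ of these.
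\item Those whose first edge joins two cells with the same label. By Lemma~\ref{lem:labels}, there are at most $4h_k/T$ of these.
\end{enumerate}
For large $n_0$, at least $\theta h_k/3-1-\theta h_k/10\ge\theta h_k/6$ triples remain. The three points of a remaining triple are consecutive in the list defining $F_k$. Their differences are $B^k(a_1,b_1)$ and $B^k(a_2,b_2)$, with $a_1,a_2,b_1,b_2$ as in Lemma~\ref{lem:offsets}. Removing the middle point therefore increases the sum by at least $cB^k$. It follows that $F_{k+1}-F_k\ge c\theta n/6$, so at most $6/(c\theta)$ levels are heavy.

A heavy level contributes at most $2\eps n$ edges to $M$, and any other positive level contributes at most $2\eps\theta n$. Since $\eps K\le2\ln(1/\eta)$,
\[
|M|\le\eta n+\frac{12\eps}{c\theta}\,n+2\eps K\theta n\le4\eta n .\qedhere
\]
\end{proof}

\subsection{Noncrossing Matchings of Mixed and Internal Edges}

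Put
\[
\sigma=\frac1{q+1},\qquad\kappa=\frac1{q(q+1)} .
\]
Then $\sigma+\kappa=1/q$ and $2\sigma+q(\sigma-\kappa)=1$. The main term $\sigma(a+b)$ in the next lemma is the one found in \cite{BukhGuruswami}. The additional penalty for intervals of unequal lengths will allow us to handle the internal edges.

\begin{lemma}\label{lem:mixed}
Let $0\le k\le K$, let $I,J$ be intervals, and put $a=|I|_k$ and $b=|J|_k$. Every noncrossing matching $M$ of mixed edges between $I\cap\Omega_k$ and $J\cap\Omega_k$ satisfies
\[
|M|\le\sigma(a+b)-\kappa|a-b|+O\!\left(B^k+\frac{a+b}B\right).
\]
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=0$ there are no mixed edges, and $\kappa\le\sigma$. Let $k\ge1$. By symmetry, assume that $a\le b$.

Cut $I$ and $J$ at the boundaries of the runs of level $k$. By Lemma~\ref{lem:blocks}, $M$ has $O(1+(a+b)/B^k)$ pieces. Consider a piece that spans intervals $I',J'$, and put $a'=|I'|_k$ and $b'=|J'|_k$. Since its edges are mixed, at most one of $I',J'$ lies in a run of level $k$. Up to an error $O(B^{k-1}+(a'+b')/B)$, its size is bounded as follows.
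\begin{enumerate}
\item If neither interval lies in such a run, the induction hypothesis gives $(\sigma+\kappa)a'+(\sigma-\kappa)b'$.
\item If $J'$ does, all its edges carry one symbol, and Eq.~\eqref{eq:balanced} gives $a'/q=(\sigma+\kappa)a'$.
\item If $I'$ does, Eq.~\eqref{eq:balanced} gives $\min\{a',b'/q\}\le2\sigma a'+(\sigma-\kappa)b'$.
\end{enumerate}
Summing over the pieces and using Eq.~\eqref{eq:level-density}, we find that, up to an error $O(B^k+(a+b)/B)$, the size of $M$ is at most
\[
(1-\eps)\bigl((\sigma+\kappa)a+(\sigma-\kappa)b\bigr)+2\sigma\eps a
=\sigma(a+b)-\bigl((1-\eps)\kappa+\eps\sigma\bigr)(b-a).
\]
The lemma follows because $\sigma\ge\kappa$.
\end{proof}

\begin{lemma}\label{lem:one-run}
Let $1\le k\le K$, and let $\rho$ be a run of level $k$ contained in an interval $I$. Every noncrossing matching $M$ of mixed edges with all ends in $\rho\cup(I\cap\Omega_{k-1})$ satisfies
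\[
|M|\le2\sigma|I|_{k-1}+O\!\left(B^{k-1}+\frac{|I|_{k-1}}B\right).
\]
\end{lemma}

\begin{proof}
Write $I$ as the union of three consecutive blocks $I_1,\rho,I_2$. Each block has a copy in $\bu$ and a copy in $\bv$. Say that an edge \emph{leaves} $I_t$ if exactly one of its ends lies in $I_t$. All edges leaving $I_t$ meet the same copy of $I_t$, since otherwise two of them would cross. Give each position of $\Omega_{k-1}$ in that copy the price $\sigma+\kappa=1/q$, and give each such position in the other copy the price $\sigma-\kappa$. If no edge leaves $I_t$, choose the copy arbitrarily. The total price is $2\sigma|I|_{k-1}$.

By Lemma~\ref{lem:blocks}, $M$ has at most five pieces. It suffices to show that, up to the stated error, the size of each piece is at most the price of the positions it spans. For a piece between the two copies of $I_t$, this is Lemma~\ref{lem:mixed}. For a piece between $I_1$ and $I_2$, both prices are $1/q\ge\sigma$, and Lemma~\ref{lem:mixed} applies again. A piece between $\rho$ and $I_t$ uses a single symbol and the copy of $I_t$ with price $1/q$, so Eq.~\eqref{eq:balanced} applies. There is no piece between the two copies of $\rho$.
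\end{proof}

\begin{lemma}\label{lem:internal}
Let $0\le k\le K$, and let $I$ be an interval. Every noncrossing matching $M$ of mixed and internal edges with all ends in $I\cap\Omega_k$ satisfies
\[
|M|\le(2\sigma+4\eps)|I|_k+O\!\left(B^k+\frac{|I|_k}B\right).
\]
\end{lemma}

\begin{proof}
An internal edge can occur only in a run on which $\bu$ and $\bv$ agree. Since $1/q\le2\sigma$, Eq.~\eqref{eq:agree} shows that $M$ has at most $2\sigma(|I|_k-|I|_{k-1})+O(B^k)$ internal edges of level $k$. This proves the case $k=0$. For $k\ge1$, we remove these edges and show by induction on $k$ that at most
\begin{equation}\label{eq:remaining}
(2\sigma+4\eps)|I|_{k-1}+O\!\left(B^k+\frac{|I|_k}B\right)
\end{equation}
edges remain. By shortening $I$ and deleting $O(B^k)$ edges, we may assume that every run of level $k$ meeting $I$ is contained in $I$.

The runs of level $k$ divide the rest of $I$ into $O(1+|I|_k/B^k)$ gaps. In each gap, mark the first and the last run that contain an internal edge of $M$, if there are any. No edge of $M$ has its ends on opposite sides of a marked run, because it would cross an internal edge in that run. Delete the marked runs from $I$, together with all edges that meet them. Marked runs have length at most $B^{k-1}$, so only $O(B^{k-1}+|I|_k/B)$ edges are deleted. The rest of $I$ consists of $O(1+|I|_k/B^k)$ intervals, and each remaining edge has both ends in one of them. To prove Eq.~\eqref{eq:remaining}, it suffices to show that each such interval $I'$ contains at most
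\begin{equation}\label{eq:each-interval}
(2\sigma+4\eps)|I'|_{k-1}+O\!\left(B^{k-1}+\frac{|I'|_{k-1}}B\right)
\end{equation}
edges.

If $I'$ contains no run of level $k$, this is the induction hypothesis. Suppose that it contains $t\ge1$ such runs. Then no part of $I'$ lies between the two marked runs of one gap, so all remaining edges in $I'$ are mixed. Two consecutive runs of level $k$ are separated by at least $(3/4-\eps)B^k\ge B^k/2$ positions of $\Omega_{k-1}$. Hence at most
\[
2\eps B^k(t-1)\le4\eps|I'|_{k-1}
\]
edges meet one of the last $t-1$ runs of level $k$ in $I'$. Lemma~\ref{lem:one-run} applies to the other edges and gives Eq.~\eqref{eq:each-interval}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
First suppose that Eq.~\eqref{eq:generic} holds. Split a largest noncrossing matching into its parallel edges and its other edges. Lemma~\ref{lem:parallel}, and Lemma~\ref{lem:internal} with $k=K$ and $I=[n]$, give
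\[
\LCS(\bu,\bv)\le(2\sigma+4\eps+4\eta)n+O(B^K+n/B)\le(2\sigma+6\eta)n,
\]
provided that we first fix $B$ large enough and then take $n_0$ large.

Now let $\mathbf z,\mathbf z'$ be distinct nonzero words of $\cC_0$. Each of $\mathbf z$, $\mathbf z'$ and $\mathbf z-\mathbf z'$ has at most $\eta n_0$ zero coordinates. Since $Q\ge3$, we can arrange Eq.~\eqref{eq:generic} by changing at most $3\eta n_0$ coordinates of $\mathbf z$ and $\mathbf z'$ in total. This alters at most $3\eta n$ symbols of their encodings, so
\[
\LCS(E(\mathbf z),E(\mathbf z'))\le(2\sigma+9\eta)n .
\]
Finally, a nonzero codeword of $\cC$ has at most $(1/q+\eta)n\le(2\sigma+\eta)n$ zero symbols. This bounds its LCS with the zero codeword and completes the proof.
\end{proof}

Combining the two theorems answers Questions 1 and 2 for large alphabets.

\begin{corollary}\label{cor:final}
For every prime power $q$,
\[
1-\frac2{q+1}\le\dlin(q)\le\delta(q)\le1-\frac2{q+q^{2/3}} .
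\]
Both thresholds equal $1-2/q+O(q^{-4/3})$, and for $\delta(q)$ this estimate holds for all integers $q\ge2$. As $\eps\to0$, the smallest $q$ for which codes of positive rate can correct a fraction $1-\eps$ of insdel errors is $(2+o(1))/\eps$. The same is true for linear codes.
\end{corollary}

\begin{proof}
The estimates follow from Theorems~\ref{thm:upper} and \ref{thm:linear} and Eq.~\eqref{eq:bgh}. For the last two assertions, the condition $q+q^{2/3}\ge2/\eps$ is necessary, and any prime $q>2/\eps$ is sufficient. The smallest such prime is $(2+o(1))/\eps$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We determined the leading term of the distance from one of the zero-rate threshold for insertions and deletions, and showed that linearity does not affect it. Both parts of the argument cut noncrossing matchings into pieces between blocks. For the upper bound, this produced potentials whose cyclic triangles could be counted exactly. For the construction, it reduced the analysis to one level of runs at a time.

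The exact thresholds remain open for every fixed $q$. For binary codes we now have
\[
\sqrt2-1\le\delta(2)\le\frac1{1+2^{1/3}}<0.4425 .
\]
The proof of Proposition~\ref{prop:family} leads to the inequality $\sum_a(p_a-\alpha)_+^3\le\alpha^3$ for the symbol frequencies $p_a$. The same inequality with squares in place of cubes would imply equality in Eq.~\eqref{eq:bgh}. We do not know whether it holds, since the cancellation in Lemma~\ref{lem:trace} requires an odd number of words. It would also be interesting to decide whether $\dlin(q)=\delta(q)$ for each prime power $q$, and to obtain the codes of Section~\ref{sec:linear} with larger rates and efficient decoding.

\end{document}
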